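\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
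\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathrm U}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\title{Positive classes in equivariant cohomology\\ and global quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a compact orbispace with compact Lie isotropy groups is the quotient of an action of a compact Lie group if and only if it has a rational cohomology class of degree four that is positive definite on every isotropy algebra. This determines which isotropy data come from cohomogeneity-one actions and which compact Lie groups are amalgamation bases.
\end{abstract}

\section{Introduction}

A cohomogeneity-one action of a compact Lie group $G$ with orbit space a closed interval is assembled from three isotropy groups $H\le K^\pm\le G$ \cite{Mostert}. Its homotopy orbit space is the double mapping cylinder of
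\begin{equation}\label{eq:cyl}
BK^-\longleftarrow BH\longrightarrow BK^+,
\end{equation}
in which $G$ no longer appears. Carlson, Goertsches, He, and Mare \cite{CGHM} determined the rational cohomology ring of this space; in even degrees it is the fiber product of $H^*(BK^\pm)$ over $H^*(BH)$. The ambient group nevertheless leaves a trace. When all three groups have the same rank, for instance, they use $G$ to see that the Weyl groups of $K^\pm$ generate a finite group. This raises a converse question. Which pairs of embeddings $H\to K^\pm$ come from an action at all, and can one tell from the cohomology?

The question makes sense in every cohomogeneity. By the slice theorem, an action is glued from local models $[Y/K]$ with $K$ compact. An object glued from such models is an \emph{orbispace} (Definition~\ref{def:orbi}); proper Lie groupoids with compact orbit space are the smooth examples. The global quotient problem asks when an orbispace is equivalent to $[M/G]$ for a single compact Lie group $G$. Equivalently, it asks for a \emph{faithful} vector bundle, one on whose fibers all isotropy groups act faithfully.

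For finite isotropy groups there is no obstruction. After partial results of L\"uck--Oliver \cite{LO} and Henriques--Metzler \cite{HM}, this was proved by Pardon \cite{Pardon}. For isotropy of positive dimension there are counterexamples \cite{LO,Trentinaglia}, and already over an interval one meets the failure of amalgamation for compact groups studied by Bergman \cite{Bergman}. We know of no earlier general criterion, even for \eqref{eq:cyl}.

Recall that $H^4(BK;\R)$ is the space of $\Ad(K)$-invariant quadratic forms on $\fk$. Call a class $Q\in H^4(\X;\Q)$ \emph{positive} if its restriction to every isotropy group of $\X$ is positive definite. Classes of this kind appear in Halpern-Leistner's work on instability for algebraic stacks \cite{HL}. The degree-four Chern character of a faithful bundle is positive, and our main result is a converse in the spirit of Kodaira's embedding theorem.

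\begin{theorem}\label{thm:main}
Let $\X$ be an orbispace. A class $Q\in H^4(\X;\Q)$ is positive if and only if there are a faithful complex vector bundle $V$ on $\X$ and a rational $c>0$ with $\ch_2V=cQ$. In particular, $\X$ is the quotient of an action of a compact Lie group if and only if it has a positive class.
\end{theorem}

\begin{theorem}\label{thm:smooth}
A proper Lie groupoid with compact orbit space is Morita equivalent to the action groupoid of a compact Lie group on a closed manifold if and only if the rational cohomology of its classifying space contains a positive class.
\end{theorem}

When the isotropy groups are finite, the zero class is positive, and we recover Pardon's theorem for compact orbifolds. Over an interval the criterion becomes a matter of linear inequalities.

\begin{theorem}\label{thm:cyl}
For embeddings $H\to K^\pm$ of compact Lie groups, the following are equivalent.
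\begin{enumerate}
\item[(a)] There are embeddings of $K^\pm$ in a compact Lie group $G$ which agree on $H$. Thus \eqref{eq:cyl} is the homotopy orbit space of the cohomogeneity-one $G$-space with isotropy groups $H\le K^\pm$.
\item[(b)] There are $\Ad(K^\pm)$-invariant inner products on $\fk^\pm$ which agree on $\fh$.
\item[(c)] The double mapping cylinder \eqref{eq:cyl} has a positive class.
\end{enumerate}
\end{theorem}

A compact group $H$ is an \emph{amalgamation base} if any two compact groups containing $H$ embed in a third by maps agreeing on $H$. The problem of finding these groups \cite{Bergman} now has a complete answer in the Lie case.

\begin{corollary}\label{cor:base}
A compact Lie group $H$ is an amalgamation base if and only if its adjoint representation on $\fh$ is zero or irreducible over $\R$.
\end{corollary}

The bundle in Theorem~\ref{thm:main} is built one cell at a time. Each cell imposes linear conditions on a character of the structure group, and the difficulty is to satisfy them with nonnegative multiplicities. For finite groups one can add copies of the regular representation, but in positive dimension there are infinitely many inequalities to meet. We use the positive class twice. It provides a virtual solution whose high powers are nearly Gaussian, with exponentially small negative multiplicities. It also lets us pass to centralizers, by induction on dimension, and transfer solutions back so as to remove those multiplicities at subexponential cost. Section~\ref{sec:transfer} recalls the transfer, Section~\ref{sec:reps} carries out this argument, Section~\ref{sec:bundles} attaches the cells, and Section~\ref{sec:cyl} returns to cohomogeneity one.

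\section{The transfer}\label{sec:transfer}

Compact Lie groups need not be connected, and representations are complex. We regard elements of $R(G)\otimes\C$ as class functions, with the usual Hermitian pairing. For real combinations of irreducibles, $\xi\ge\xi'$ means that every multiplicity of $\xi-\xi'$ is nonnegative. For a representation $U$ we put $e(U)=\sum(-1)^k\Lambda^kU$, which has character $\det(1-U(g))$.

We normalize the identification of $H^4(BG;\R)$ with invariant quadratic forms so that $2\ch_2F$ is the \emph{trace form} $X\mapsto-\operatorname{tr}F(X)^2$. A \emph{metric} on $G$ is a positive definite $q\in H^4(BG;\Q)$. It lets us treat weights as vectors, the weight $\nu$ sending $\exp X$ to $e^{i\ip{\nu,X}}$. For an irreducible $\lambda$, let $|\lambda|$ be the greatest length of its weights. The number of $\lambda$ with $|\lambda|\le R$, and their dimensions, are bounded by a polynomial in $R$.

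Let $x\in\fg$ have centralizer $L=G_x$ and adjoint orbit $O\cong G/L$. Write $\fg_\C=\fn^-\oplus\fl_\C\oplus\fn^+$ according to the signs of the $x$-weights. Define additive maps $I,t\colon R(L)\to R(G)$ by
\[
I(\tau)=\sum_\lambda\ip{\tau,\ \lambda|_L\cdot e(\fn^-)}\,\lambda,
\qquad t(p)=I\big(p\cdot e(\fn^-)\big).
\]
The sum is finite by the proof of Lemma~\ref{lem:kostant}. The multiplicity of $\lambda$ in $t(p)$ is $\ip{p\cdot e(\fg_\C/\fl_\C),\lambda|_L}$. So by Bott's theorem on homogeneous operators \cite{Bott}, $t(p)$ is the index of the de Rham operator of $O$ twisted by $p$; this is Segal's induction \cite[\S2]{Segal}. For $y=\Ad(h)x$, let $p_y$ denote the class function $g\mapsto p(h^{-1}gh)$ on $G_y$.

\begin{lemma}\label{lem:fixed}
Let $S$ be a torus commuting with $g\in G$. For all $s\in S$,
\[
t(p)(gs)=\sum_C\chi(C)\,p_y(gs),
\]
where $C$ runs over the components of $O^g\cap O^S$ and $y$ is any point of $C$. Moreover, $\sup|t(p)|\le\dim H^*(O;\Q)\cdot\sup|p|$.
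\end{lemma}

\begin{proof}
For $S=1$ this is the Lefschetz formula \cite{AS} for the twisted de Rham operator; the number $p_y(g)$ is locally constant on $O^g$. In general, apply that case to $gs$, and recall that passing to the $S$-fixed set of a component of $O^{gs}$ preserves its Euler characteristic. The components of $O^g$ are compact homogeneous spaces, so their Euler characteristics are nonnegative. These sum to the Lefschetz number of $g$, which gives the bound.
\end{proof}

\begin{lemma}\label{lem:kostant}
Let $\tau$ be an irreducible representation of $L$, and let $\rho$ be half the sum of the positive roots of $G$.
\begin{enumerate}
\item[(a)] Every constituent $\lambda$ of $I(\tau)$ has $|\lambda|\le|\tau|+2|\rho|$.
\item[(b)] If the weights of $\tau$ have positive inner product with all roots in $\fn^+$, then $I(\tau)=\sum_\lambda\ip{\tau,\lambda^{\fn^+}}\lambda\ge0$.
\end{enumerate}
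\end{lemma}

\begin{proof}
We have $\lambda|_L\cdot e(\fn^-)=\sum(-1)^kH^k(\fn^+;\lambda)$. Choose positive roots including those in $\fn^+$. By Kostant's theorem \cite{Kostant}, the highest weights of $H^k(\fn^+;\lambda)$ for the identity component $L_0$ have the form $\nu=w(\mu+\rho)-\rho$, where $\mu$ is a highest weight of $\lambda|_{G_0}$ and $w$ has length $k$. Hence $|\mu+\rho|=|\nu+\rho|$, which gives (a). If $\nu$ is dominant for $G_0$, then $w=1$, which gives (b).
\end{proof}

\section{Compatible representations}\label{sec:reps}

\begin{definition}\label{def:system}
A \emph{system} consists of finitely many compact Lie groups $G_v$ with metrics $q_v$, and finitely many \emph{conditions} on tuples $f=(f_v)$ in $\V=\prod_vR(G_v)\otimes\C$. There are two types of condition.
\begin{enumerate}
\item[(I)] We are given embeddings $\iota\colon K\to G_v$ and $\iota'\colon K\to G_{v'}$ with $\iota^*q_v=\iota'^*q_{v'}$. The condition is $\iota^*f_v-\iota'^*f_{v'}=0$.
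\item[(II)] We are given commuting closed subgroups $K,Z\le G_v$, with $Z$ connected and $\fk\perp\fz$, and a principal $Z$-bundle over a sphere $S^{2j}$, $j\ge1$. Let $\alpha$ be its characteristic number, a linear functional on $Z$-invariant power series on $\fz$ that depends only on the term of degree $j$. It is normalized to send the character of a representation to $\ch_j[S^{2j}]$ of the associated bundle. We require that $\alpha(q_v|_\fz)=0$. The condition is
\[
\alpha\big(X\mapsto f_v(g\exp X)\big)=0\qquad\text{for all }g\in K.
\]
\end{enumerate}
A solution is \emph{genuine} if each $f_v$ is a representation, and \emph{faithful} if each $f_v$ is a faithful representation.
\end{definition}

If a representation $f_v$ restricts to $K\times Z$ as $\bigoplus\tau\otimes\sigma_\tau$, the left side of (II) is $\sum\alpha(\sigma_\tau)\tau\in R(K)$. So all the conditions are rational linear equations in the multiplicities. Since products vanish in $\tilde H^*(S^{2j})$, we have $\alpha(\phi\phi')=\alpha(\phi)\phi'(0)+\phi(0)\alpha(\phi')$. Hence the solutions form a subalgebra of $\V$. It is closed under the operations $f(g)\mapsto f(g^n)$ for $n\in\Z$. By Newton's identities, symmetric polynomials in the eigenvalues of a genuine solution are again solutions.

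\begin{theorem}\label{thm:reps}
Every system has a faithful solution $(F_v)$ such that the trace form of $F_v$ is $aq_v$, for one rational number $a>0$.
\end{theorem}

The proof occupies this section. We fix a system, put $d=\max\dim G_v$, and assume the theorem for smaller $d$. We also fix an integer $M\ge3$ exceeding every $j$ that occurs in a condition. Call $\xi\in\V$ \emph{flat} if $\xi_v(\exp X)=O(|X|^3)$ for all $v$.

\subsection{Centralizers}

Let $x$ be a unit vector in some $\fg_v$, and let $A$ be the torus $\overline{\exp\R x}$. Let $\OO$ be the smallest subset of $\coprod_w\fg_w$ that contains $x$, is invariant under the adjoint actions, and satisfies
\[
\iota(y)\in\OO\iff\iota'(y)\in\OO\qquad(y\in\fk)
\]
for each condition of type (I). Each $y\in\OO$ is the image of $x$ under a unique embedding of $A$, and this embedding is isometric. A torus receives only finitely many isometric embeddings of $A$, because a lattice has finitely many vectors of each length. So $\OO$ is a finite union of adjoint orbits $O_i$.

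Choose a point in each $O_i$, one of them being $x$, and let $L_i$ be its centralizer. We regard $A$ as a central subgroup of every $L_i$, and write $x$ for each of the chosen points.

A condition and a point $y\in\OO\cap\fk$ together give a condition of the same type on the groups $L_i$: replace $K$ by $K_y$, keep $Z$, and conjugate $y$ to the chosen point of its orbit. Points conjugate under $K$ give the same condition, so finitely many arise. We call the result the \emph{centralizer system}. Every $K_y$ contains $A$. Therefore the isotypic components of a solution under $A$, being averages of its translates, are solutions.

\begin{lemma}\label{lem:levi}
The centralizer system has the following genuine solutions.
\begin{enumerate}
\item[(a)] One-dimensional solutions $\theta_\nu$ of weight $\nu$, for all $\nu$ in a lattice spanning $\fa$.
\item[(b)] A faithful solution.
\item[(c)] Solutions $E_m$, of dimension polynomial in $m$ and with weights of length $O(m)$, that contain every irreducible $\tau$ of every $L_i$ with $m\ge C(|\tau|+1)$. Here $C$ is a constant.
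\item[(d)] A solution $U$ with $0\ne U_i\supseteq\fn_i^-$, all of whose weights $u$ satisfy $\ip{u,x}<0$, and with the following property. If $K$ is embedded in $G_w$ by a condition and $y\in\OO\cap\fg_w$ does not lie in $\fk$, then $K\cap(G_w)_y$ fixes a nonzero vector of $U_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The metrics are rational, so $\fa$ is spanned by vectors $\nu$ for which the invariant form $\ip{\nu,\cdot}$ lies in $H^2(BL_i;\Q)=\Hom(L_i,S^1)\otimes\Q$ for every $i$. A multiple of $\nu$ is then the weight of a character of each $L_i$. In a condition of type (I), the two resulting characters of $K_y$ have the same differential, so they agree after we pass to a further multiple. In a condition of type (II), the character is trivial on $Z$, because $\fa\subseteq\fk\perp\fz$.

(b) Choose $\theta=\theta_\nu$ with $\nu\neq0$. Intersecting all groups with $\ker\theta$ gives a system on the groups $L_i'=\ker\theta$; the groups $Z$ are unchanged. Since $\dim L_i'<d$, this system has a faithful solution. Decompose it under the central subgroup $A'=A\cap\ker\theta$. Each component is a solution on which $A'$ acts by a character, and we extend that character to $A$. As $L_i=L_i'A$ and $K_y=(K_y\cap\ker\theta)A$, the component then extends to a solution of the centralizer system. The sum of these extensions and $\theta$ is faithful.

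(c) Let $E$ be the sum of a faithful solution, its dual, and the trivial solution. Any given representation of $L_i$ occurs in all high tensor powers of $E$. The dominant weights of $(L_i)_0$ form a finitely generated monoid. So an irreducible $\sigma$ of $(L_i)_0$ is a Cartan product of $O(|\sigma|+1)$ members of a fixed finite list, and it occurs in $E^{\otimes m}$ for $m=O(|\sigma|+1)$. An irreducible $\tau$ of $L_i$ containing $\sigma$ occurs in the induced representation, hence in $E^{\otimes m}\otimes\C[\pi_0L_i]$. Thus $\tau$ occurs in $E^{\otimes m}$ once $m\ge C(|\tau|+1)$. Put $E_m=\Sym^m(E^{\oplus r})$, with $r$ at least the dimension of each component of $E$. By Cauchy's formula it contains every constituent of $E^{\otimes m}$.

(d) Conjugated into $L_i$, the groups $K\cap(G_w)_y$ are isotropy groups of the action of $L_i$ on the compact manifold $K\backslash G_w$. So they form finitely many conjugacy classes. If $N$ is one of them and $y\notin\fk$, then the central element $x$ is not in the Lie algebra of $N$, and it acts nontrivially on $L_i/N$. Hence some irreducible representation of $L_i$ with an $N$-fixed vector has nonzero $x$-weight. After dualizing, this weight is negative. Take a tensor power of $E$ containing these finitely many representations, all the $\fn_i^-$, and some $\theta_\nu$ with $\ip{\nu,x}<0$. Let $U$ be its part of negative $x$-weight.
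\end{proof}

Write $e_n(g)=\det(1-U(g)^n)$ for $n\ge1$. For a tuple $p=(p_i)$, define $T(p)\in\V$ by $T(p)_w=\sum_{O_i\subset\fg_w}t(p_i)$. The next lemma is a form of the double coset formula \cite{Feshbach}, with the factor $e_n^M$ suppressing the unwanted terms.

\begin{lemma}\label{lem:transfer}
If $p$ is a solution of the centralizer system divisible by $e_n^M$, then $T(p)$ is a flat solution of the original system.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:levi}(d), if $g\in K$ fixes a point $y\in\OO\setminus\fk$, then $(e_n)_y(g)=0$.

Consider a condition of type (I), and apply Lemma~\ref{lem:fixed} to $\iota(g)$. A component of $\OO^g$ not contained in $\fk$ has $p_y(g)=0$ throughout, so
\[
T(p)_v(\iota g)=\sum_{C\in\pi_0((\OO\cap\fk)^g)}\chi(C)\,p_y(\iota g).
\]
The set $\OO\cap\fk$ is the same for $\iota$ and $\iota'$, and $p_y(\iota g)=p_y(\iota'g)$ because $p$ is a solution. So the condition holds.

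For a condition of type (II), apply Lemma~\ref{lem:fixed} with $S$ a maximal torus of $Z$ and $s=\exp X$. A component not contained in $\fk$ contributes $O(|X|^M)$, and $M>j$. If $C\subset\fk$, then $Z$ fixes $y\in C$, and the contribution of $C$ is the restriction of the $Z$-invariant function $X\mapsto\chi(C)p_y(g\exp X)$ on $\fz$. This function is annihilated by $\alpha$. An invariant polynomial on $\fz$ is determined by its restriction to the Lie algebra of $S$, so the condition holds.

Finally, take $g=1$ and $S$ a maximal torus of $G_w$. Since $U_i\neq0$, every term is $O(|X|^M)$.
\end{proof}

\subsection{Large weights}

From now on $\lambda$ and $\mu$ run over the irreducibles of all the $G_v$, viewed as elements of $\V$. We show that the multiplicity of $\lambda$ can be raised at the expense of substantially smaller irreducibles only.

\begin{proposition}\label{prop:shell}
There are constants $c\in(0,1)$, $C$, and $R_0\ge1$ such that for each $\lambda$ with $|\lambda|\ge R_0$ there is a flat solution $\xi_\lambda$ with integer multiplicities and
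\[
\xi_\lambda\ \ge\ \lambda-C|\lambda|^C\sum_{|\mu|\le(1-c)|\lambda|}\mu .
\]
\end{proposition}

\begin{proof}
Fix a maximal torus algebra $\ft\subset\fg_v$ and a unit vector $x\in\ft$. We shall find $\varepsilon>0$ and constants that work for all $\lambda$ having a weight $\omega$ of length $R=|\lambda|$ with $|\omega/R-x|<\varepsilon$. This suffices, by compactness of the unit sphere.

For small $\varepsilon$, the weight $\omega$ has positive inner product with the roots in $\fn^+$. Adding such a root would lengthen $\omega$, so its weight space lies in $\lambda^{\fn^+}$. Let $\tau$ be an irreducible $G_x$-constituent of $\lambda^{\fn^+}$ having the weight $\omega$. Choose $\theta_\nu$ with $\nu$ at bounded distance from $Rx$. The weights of $\tau$ have a common projection to $\fa$ and length at most $R$, so
\[
|\tau\theta_\nu^{-1}|\le|\omega-\nu|\le\varepsilon R+O(1).
\]
For a suitable $m$, the genuine solution $P=\theta_\nu E_m$ therefore contains $\tau$ and has all its weights within $C_1(\varepsilon R+1)$ of $Rx$. Here $C_1$ is independent of $\varepsilon$ and $R$.

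Let $n=\lceil\delta R\rceil$, with $\delta>0$ to be chosen, and put
\[
p=P\cdot\frac{e_n}{e_1}\cdot e_n^M,\qquad \xi_\lambda=T(p).
\]
The quotient $e_n/e_1$ is the product of $1+z+\dots+z^{n-1}$ over the eigenvalues $z$ of $U$. So $p$ is a solution with integer multiplicities, and $\xi_\lambda$ is a flat solution by Lemma~\ref{lem:transfer}. The supremum of $|p|$ is polynomial in $R$. By Lemma~\ref{lem:fixed}, the same is true of $|\xi_\lambda|$, and hence of every multiplicity of $\xi_\lambda$.

Fix $i$ and suppress it from the notation. We have $t(p)=I(Pb)$, where
\[
b=e(\fn^-)\,\frac{e_n}{e_1}\,e_n^M=\Sym(U/\fn^-)\cdot e_n^{M+1}.
\]
The second expression is a formal series graded by $x$-weight. Choose $u_0>0$ with $\ip{u,x}\le-u_0$ for all weights $u$ of $U$. Write $b=b'+b''$, where $b'$ is the part of $x$-weight greater than $-nu_0$. In that range $e_n$ equals $1$. So $b'$ is a part of $\Sym(U/\fn^-)$: it is a genuine representation containing the trivial one. Every constituent of $b$ occurs in some $U^{\otimes k}$ with $k\le(M+1)n\dim U$, and so has weights of length at most $C_2n$.

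It follows that the weights of the constituents of $Pb'$ lie within $(C_1\varepsilon+C_2\delta)R+O(1)$ of $Rx$. The squared lengths of the weights of the constituents of $Pb''$, divided by $R^2$, are at most
\[
1-2u_0\delta+2C_1\varepsilon+(C_1\varepsilon+C_2\delta)^2+O(1/R).
\]
Choose $\delta$ small and then $\varepsilon$ much smaller, for all $i$ at once. For large $R$, Lemma~\ref{lem:kostant}(b) applies to every constituent of $Pb'$, and the last display is at most $1-u_0\delta$. Then $I(Pb')\ge0$, and for the orbit of $x$ itself we have $I(Pb')\ge I(\tau)\ge\lambda$. By Lemma~\ref{lem:kostant}(a), the constituents of $I(Pb'')$ have norm at most $(1-c)R$ for some $c>0$.
\end{proof}

Put $\Omega=\sum_{|\mu|<R_0}\mu$. After enlarging $R_0$, we may assume that each component of $\Omega$ is a faithful representation.

\begin{corollary}\label{cor:cost}
There is a function $\beta(R)=\exp(C'\log^2(R+2))$ such that for every $\lambda$ some flat solution $\eta_\lambda$ satisfies $\eta_\lambda\ge\lambda-\beta(|\lambda|)\,\Omega$.
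\end{corollary}

\begin{proof}
For $|\lambda|<R_0$ take $\eta_\lambda=0$. Otherwise define recursively
\[
\eta_\lambda=\xi_\lambda+C|\lambda|^C\sum_{|\mu|\le(1-c)|\lambda|}\eta_\mu .
\]
The number of terms is polynomial in $|\lambda|$. So we need only that $\beta(R)/\beta((1-c)R)$ exceed a fixed polynomial for $R\ge1$, and this holds when $C'$ is large.
\end{proof}

\subsection{A solution peaked at the identity}

We use the following standard facts \cite[\S3]{Segal}. The algebra $R(G)\otimes\C$ is finitely generated, and $R(K)$ is a finite $R(G)$-module for $K\le G$. Every complex point of $\Spec R(G)\otimes\C$ is evaluation at an element $g\exp(-ity)$ of the complexification, with $t\ge0$ and $g\in G$ fixing $y\in\fg$. By the Atiyah--Segal completion theorem, the completion of $R(G)\otimes\C$ at the identity is the ring of $G$-invariant power series on $\fg$.

\begin{lemma}\label{lem:finite}
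There are flat solutions $\xi_1,\dots,\xi_r$ with integer multiplicities such that $\V$ is a finite module over $\C[\xi_1,\dots,\xi_r]$.
\end{lemma}

\begin{proof}
Fix a unit vector $x\in\ft\subset\fg_v$. Put $p=\theta_\nu e_1^M$, with $\nu$ at bounded distance from $Nx$, and put $\xi=T(p)$. We claim that if $N$ is large, then $|\xi_v(g\exp(-ity))|\to\infty$ as $t\to\infty$, uniformly for unit vectors $y\in\ft$ near $x$ and elements $g$ fixing $y$.

For $y$ near $x$ we have $G_y\le G_x$, by the slice theorem. Apply Lemma~\ref{lem:fixed} with $S=\overline{\exp\R y}$, and continue the resulting identity analytically. The point $x$ is fixed by $g$ and $S$. Any other fixed point $x'\in\OO$ commutes with $y$, hence with $x$, so it can be conjugated into the finite set $\OO\cap\ft$ by an element fixing $x$. Thus $\ip{x',x}\le1-3\gamma$ for some fixed $\gamma>0$, and $x$ is an isolated fixed point.

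Suppose $|y-x|<\gamma$. The terms with $x'\ne x$ are $O(e^{t(N(1-2\gamma)+C)})$, where $C$ is independent of $N$. The weights of $U$ are negative on $y$ when $y$ is near $x$, so the factor $e_1$ at $x$ tends to $1$ as $t\to\infty$. The term at $x$ therefore has modulus at least $\frac12e^{t(N(1-\gamma)-C)}$ for large $t$. This proves the claim.

Cover the unit sphere of $\ft$ by finitely many such neighborhoods, for each $v$. The corresponding solutions define a polynomial map $\Spec\V\to\C^r$ which is proper in the classical topology. A proper morphism of affine varieties is finite.
\end{proof}

\begin{proposition}\label{prop:peak}
There is a real-valued solution $h$ with $h(g^{-1})=h(g)$ and $0<h\le1$, such that $h_v(g)=1$ only for $g=1$, and
\[
h_v(\exp X)=1-\kappa q_v(X)+O(|X|^3)
\]
for one constant $\kappa>0$.
\end{proposition}

\begin{proof}
Let $\fm$ be the ideal $(\xi_1,\dots,\xi_r)$ of $\C[\xi_1,\dots,\xi_r]$. Let $\W$ be the product of the algebras $R(K)\otimes\C$ over all conditions. The left sides of the conditions define a map $D\colon\V\to\W$. Because the $\xi_k$ are solutions, $D$ is a homomorphism of finite $\C[\xi_1,\dots,\xi_r]$-modules. By the Artin--Rees lemma, $D\V\cap\fm^s\W\subseteq D(\fm\V)$ for some $s$.

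The $\xi_k$ have finitely many common zeros in $\Spec\V$, among them the identity elements. Choose $f\in\V$ agreeing to very high order with the power series $q_v$ at each identity element, and with the constant $1$ at each other common zero. These local data satisfy the conditions. Indeed, constants do, and an embedding sends only the identity to the identity. At the identity, a condition of type (I) holds because $\iota^*q_v=\iota'^*q_{v'}$. One of type (II) holds because, for $Y\in\fk$,
\[
\alpha\big(X\mapsto q_v(Y+X)\big)=\alpha\big(X\mapsto q_v(Y)+q_v(X)\big)=0 .
\]
Each component of $D$ is either a difference of restrictions or a derivation, so $Df$ vanishes to high order at all the finitely many points of $\Spec\W$ over $\fm$. Thus $Df\in\fm^s\W$. Subtracting from $f$ an element of $\fm\V$, we obtain a solution $f_0$ which equals $q_v+O(|X|^3)$ at the identity of $G_v$ and equals $1$ at the other common zeros.

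The solutions are closed under complex conjugation of functions and under inversion. Averaging, we may assume that $f_0$ is real-valued on the compact groups and invariant under inversion. It is positive near the common zeros of the $\xi_k$ in those groups, except at the identity elements themselves. For large $B$, the solution $f_1=f_0+B\sum|\xi_k|^2$ is therefore positive except at the identity elements. Take $h=1-\kappa f_1$ with $\kappa$ small.
\end{proof}

Write $h^n=\sum a_n(\lambda)\lambda$. The coefficients are real, and they vanish unless $|\lambda|=O(n)$. The following is a local limit theorem of a familiar kind; compare Handelman's study \cite{Handelman} of the positivity of powers of characters.

\begin{lemma}\label{lem:gauss}
There are $c,C>0$ such that $a_n(\lambda)\ge-Ce^{-cn}\dim\lambda$ for all $n$ and $\lambda$. For each fixed $\lambda$, we have $a_n(\lambda)\ge cn^{-d/2}$ for large $n$.
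\end{lemma}

\begin{proof}
Work on one group $G=G_v$. The functions $h^n/\int h^n$ form an approximate identity, and $\int h^n$ is of order $n^{-\dim G/2}$. This gives the second claim.

For the first, let $r>0$ be small. Up to an error $O(e^{-cn}\dim\lambda)$, the integral $a_n(\lambda)=\int h^n\bar\lambda$ may be taken over $\exp\{|X|\le r\}$. Let $w(X)^2$ be the Jacobian of $\exp$. For an irreducible $\sigma$ of $G_0$ with highest weight $\mu$, Kirillov's character formula \cite{Kirillov} says that $w(X)\sigma(\exp X)/\dim\sigma$ is the average of $e^{i\ip{\eta,X}}$ over the orbit of $\mu+\rho$. It therefore suffices to show, uniformly in $\eta\in\fg$, that
\[
J_n(\eta)=\int_{|X|\le r}e^{n\psi(iX)-i\ip{\eta,X}}\,w(X)\,dX\ \ge\ -Ce^{-cn},
\]
where $\psi(iX)=\log h(\exp X)$. Both $\psi$ and $w$ are even, holomorphic near $0\in\fg_\C$, and real on $\fg$ and $i\fg$. So $J_n$ is real. Also $\psi(Y)=\kappa q(Y)+O(|Y|^4)$.

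For $r$ small, Taylor's formula gives $\operatorname{Re}\psi(Y+iX)\le\psi(Y)-c_0|X|^2$ whenever $|X|,|Y|\le r$. Choose $r'\le r$ such that $\psi(Y)\le c_0r^2/2$ for $|Y|\le r'$. If $|Y|\le r'$ and $\ip{\eta,Y}\ge0$, then shifting the contour gives
\begin{equation}\label{eq:shift}
J_n(\eta)=\int_{|X|\le r}e^{n\psi(Y+iX)-\ip{\eta,Y+iX}}\,w(X-iY)\,dX+O(e^{-c_0r^2n/2}).
\end{equation}
The image of $\{|Y|\le r'\}$ under $\nabla\psi$ contains a ball about $0$, of radius $\vartheta$ say.

If $|\eta|\le\vartheta n$, choose $Y$ with $n\nabla\psi(Y)=\eta$; then $\ip{\eta,Y}\ge0$ by convexity. The linear term in $X$ drops out of the exponent. By Laplace's method, the integral in \eqref{eq:shift} is
\[
e^{n\psi(Y)-\ip{\eta,Y}}\,n^{-\dim G/2}\,\big(k(Y)+o(1)\big)
\]
uniformly in $Y$, with $k$ positive and bounded away from zero. So its real part is positive for large $n$.

If $|\eta|\ge\vartheta n$, take $Y=s\eta/|\eta|$, with $s>0$ so small that $\psi\le\vartheta s/2$ on the sphere of radius $s$. The integral is then $O(e^{-\vartheta sn/2})$.
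\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reps}]
Consider the solution
\[
F=h^n+\sum_{a_n(\lambda)<0}|a_n(\lambda)|\,\eta_\lambda .
\]
The sum has polynomially many terms, all with $|\lambda|=O(n)$. By Corollary~\ref{cor:cost} and Lemma~\ref{lem:gauss},
\[
F\ \ge\sum_{a_n(\lambda)>0}a_n(\lambda)\lambda\ -\ e^{-cn+O(\log^2n)}\,\Omega .
\]
The finitely many irreducibles in $\Omega$ have $a_n\ge cn^{-d/2}$. So for large $n$, all multiplicities of $F$ are nonnegative, and those of the irreducibles in $\Omega$ are positive. Since the $\eta_\lambda$ are flat, the trace form of $F_v$ is $aq_v$ with $a=2n\kappa$.

The finitely many positive multiplicities of $F$ and the number $a$ thus solve a system of homogeneous linear equations with rational coefficients. Choose a nearby rational solution and clear denominators.
\end{proof}

\section{Vector bundles on orbispaces}\label{sec:bundles}

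We use topological stacks and their classifying spaces as in \cite{Noohi}; one may equally use the local quotient groupoids of \cite{FHT}. The cohomology of $\X$ is that of its classifying space $B\X$. We need only three formal properties. Vector bundles glue along open covers, $B$ turns a cover by two open sets into a homotopy pushout, and $B[Y/K]$ is the homotopy orbit space $Y_K$.

\begin{definition}\label{def:orbi}
Let $K$ be a compact Lie group. A $K$-space $Y$ is \emph{triangulable} if, given a compact invariant subset and a cover of $Y$ by invariant open sets, the subset has a neighborhood which is a finite $K$-CW complex whose closed cells are subcomplexes, each contained in a member of the cover. An \emph{orbispace} is a topological stack $\X$ whose orbit space $|\X|$ is compact Hausdorff and is covered by open sets over which $\X$ is equivalent to $[Y/K]$, for some compact Lie group $K$ and triangulable $K$-space $Y$.
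\end{definition}

Smooth $K$-manifolds are triangulable \cite{Illman}, as are open cones on orbits $K/H$. A proper Lie groupoid is locally Morita equivalent to the action of a compact isotropy group on an invariant open subset of a representation \cite{Zung,CS}. So it defines an orbispace when its orbit space is compact.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The trace form of a faithful representation is positive definite. So $\ch_2$ of a faithful bundle is positive, and every global quotient has a positive class. Conversely, the unitary frame bundle of a faithful bundle of rank $n$ has trivial isotropy. It is therefore a space $M$, and $\X\simeq[M/\U(n)]$.

It remains to construct the bundle from a positive class $Q$. Call a bundle \emph{good} if it is faithful and its $\ch_2$ is a positive multiple of the restriction of $Q$. Good bundles remain good when we take multiples or add trivial summands. Give $\U(n)$ the trace form $q$ of its standard representation. If $F$ is a faithful representation of $\U(n)$ with trace form $aq$, and $V$ is good of rank $n$, then the associated bundle $F(V)$ is good, since $\ch_2F(V)=a\ch_2V$.

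\medskip\noindent\emph{Reduction to one cell.}
Suppose there is a good bundle on an open neighborhood $N$ of a compact set $A\subset|\X|$. Let $A'$ be a compact subset of a chart $[Y/K]$. By compactness of $|\X|$, it suffices to find a good bundle on a neighborhood of $A\cup A'$.

Choose an open $N'\supset A$ with closure in $N$. Choose a finite $K$-CW neighborhood $P\subset Y$ of the preimage of $A'$, each closed cell of which either lies over $N$ or misses the preimage of $\overline{N'}$. Let $P_0$ be the union of the closed cells meeting that preimage. Let $P_0\subset P_1\subset\dots\subset P_l=P$ be obtained by adding one cell at a time, and let $B_i$ be the homotopy pushout of
\[
B(\X|_N)\longleftarrow(P_0)_K\longrightarrow(P_i)_K .
\]
It maps to $B\X$, and we pull $Q$ back to it. By a \emph{bundle at stage $i$} we mean a bundle on $\X|_N$, a $K$-bundle on $P_i$, and an isomorphism between them over $P_0$. Such a triple has a Chern character in $H^*(B_i;\Q)$, so we may ask that it be good.

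There is a good bundle at stage $0$. A good bundle at stage $l$ glues to a bundle over the union of $N'$ and the interior of $P/K$. The classifying space of this union maps to $B_l$ over $B\X$, so the glued bundle is good. It is thus enough to pass from stage $i-1$ to stage $i$.

Let $V$ be good at stage $i-1$, of rank $n$, with $\ch_2V=cQ$. Let the next cell be $K/H\times D^{k+1}$. Pulling $V$ back along the attaching map gives an $H$-bundle over the trivial $H$-space $S^k$, with faithful fibers. We must extend it over $D^{k+1}$, and any extension is again faithful. For any extension, the error $\ch_2-cQ$ comes from
\begin{equation}\label{eq:rel}
H^4(B_i,B_{i-1};\Q)\cong H^{3-k}(BH;\Q).
\end{equation}
This group vanishes when $k$ is even.

\medskip\noindent\emph{The case $k=-1$.}
The new cell is a disjoint orbit, on which $Q$ is a metric for $H$. Theorem~\ref{thm:reps}, with no conditions, gives a good representation of $H$. Take multiples of it and of $V$ to equalize the constants, and add trivial summands to equalize the ranks.

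\medskip\noindent\emph{The case $k=0$.}
The two endpoints give embeddings $\iota,\iota'\colon H\to\U(n)$. Since $Q$ extends over the cell, $\iota^*q=\iota'^*q$. This is a condition of type (I). If $F$ is the representation given by Theorem~\ref{thm:reps}, then $F(V)$ has isomorphic fibers at the two endpoints, and so it extends.

\medskip\noindent\emph{The case $k=2j\ge2$.}
The fiber embeds $H$ in $\U(n)$, and the bundle over $S^{2j}$ is associated to a principal bundle for the centralizer of $H$, a product of unitary groups. We reduce its structure group to a subgroup $Z$ as follows.

If $j=1$, the clutching loop is homotopic to a one-parameter subgroup; let $Z$ be its image and $\zeta$ its generator. If $j\ge2$, let $Z$ be the commutator subgroup of the centralizer. Since $Q$ extends over the cell, the class $\ch_2V\in H^4(S^{2j}\times BH;\Q)$ is pulled back from $BH$. For $j=1$ this says that $\zeta\perp\fh$, and for $j=2$ it says that $\alpha(q|_\fz)=0$. For $j\ge2$ we have $\fz=[\fz,\fz]\perp\fh$ automatically, and for $j\neq2$ we have $\alpha(q|_\fz)=0$ by degree. So we have a condition of type (II).

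Let $F$ be given by Theorem~\ref{thm:reps}, and write $F(V)|_{S^{2j}}=\bigoplus\tau\otimes W_\tau$, with $\tau$ running over irreducibles of $H$. The condition says that $\ch_jW_\tau=0$ for all $\tau$. Each $W_\tau$ is therefore stably trivial. After we replace $F$ by a large multiple, the $W_\tau$ are trivial, and $F(V)$ extends.

\medskip\noindent\emph{The case of odd $k\ge1$.}
Write $V|_{S^k}=\bigoplus\tau\otimes W_\tau$. Since $\tilde K(S^k)=0$, we may replace $V$ by a multiple so that the $W_\tau$ are trivial and of large rank. Choose an extension. The group \eqref{eq:rel} is nonzero only for $k=1$ and $k=3$.

Changing the trivialization of $W_\tau$ by a generator of $\pi_k\U(\operatorname{rank}W_\tau)\cong\Z$ changes the error by $\pm c_1(\tau)\in H^2(BH;\Q)$ if $k=1$, and by $\pm\dim\tau\in H^0(BH;\Q)$ if $k=3$. These classes span \eqref{eq:rel}. For $k=3$ this is clear. For $k=1$, an $H$-invariant vector of $\fh$ acts by a scalar on each $\tau$. If it is annihilated by all the $c_1(\tau)$, it acts trivially on the faithful fiber and so is zero. Passing to a further multiple makes the error an integer combination of these classes, and we remove it by changing the trivializations.
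\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Necessity is as before. For sufficiency, the construction above can be kept smooth. At each step we glue a bundle $F(V)$, which is smooth by induction, to a $K$-bundle over a smooth $K$-manifold. That $K$-bundle has a smooth structure, and the gluing isomorphism is homotopic to a smooth one. The groupoid acts freely and properly on the unitary frame bundle of the resulting faithful bundle. The quotient is a closed $\U(n)$-manifold whose action groupoid is Morita equivalent to the given one.
\end{proof}

\begin{example}
In higher dimensions it is not enough that the isotropy algebras carry compatible inner products. Consider the $S^1$-gerbe over $S^3$ whose class generates $H^3(S^3;\Z)$. Its classifying space fibers over $S^3$ with fiber $BS^1$, and the generator $u\in H^2(BS^1)$ has $d_3(u^2)=2u\,[S^3]\neq0$. So there is no positive class, and we recover the well-known fact that this gerbe is not a global quotient.
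\end{example}

\begin{remark}
The proof gives no useful bound on the rank of the bundle. It also says nothing about noncompact orbit spaces.
\end{remark}

\section{Double mapping cylinders}\label{sec:cyl}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
A bi-invariant metric on $G$ shows that (a) implies (b). By the Mayer--Vietoris argument of \cite[\S3]{CGHM}, which does not use $G$, the fourth rational cohomology group of \eqref{eq:cyl} is
\[
H^4(BK^-;\Q)\times_{H^4(BH;\Q)}H^4(BK^+;\Q).
\]
Its realification is the space of pairs of invariant quadratic forms that agree on $\fh$. Positive definiteness is an open condition, so (b) and (c) are equivalent.

A positive class makes $K^\pm$ a system with one condition, of type (I). Theorem~\ref{thm:reps} gives faithful representations of $K^\pm$ whose restrictions to $H$ are isomorphic. After conjugating one of them, we obtain (a) with $G=\U(n)$.
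\end{proof}

If $K^\pm$ act linearly and transitively on spheres with isotropy $H$, the $G$-space in Theorem~\ref{thm:cyl} is a closed smooth manifold. So the theorem describes all the isotropy data of smooth cohomogeneity-one actions over an interval.

\begin{proof}[Proof of Corollary~\ref{cor:base}]
Suppose $\fh$ is zero or irreducible, so that its invariant inner product is unique up to scale. Then condition (b) of Theorem~\ref{thm:cyl} can be met by rescaling, for any two compact Lie groups containing $H$. If $K^\pm\supseteq H$ are arbitrary compact groups, their Lie quotients in which $H$ embeds separate points. Amalgamate each pair of such quotients, and take the product.

Suppose instead that $\fh$ is reducible. Then $H$ has two metrics that are not proportional. Theorem~\ref{thm:reps} realizes multiples of them as trace forms of faithful representations. Adding the dual representations gives embeddings $H\to\mathrm{SU}(n_\pm)$. The invariant inner product on $\mathfrak{su}(n_\pm)$ is unique up to scale, so (b) fails. A compact group amalgamating these two embeddings would have a Lie quotient that does so, which Theorem~\ref{thm:cyl} rules out.
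\end{proof}

\subsection{The case of equal ranks}

Here the finiteness observed in \cite[\S5]{CGHM} turns out to be the only constraint.

\begin{corollary}
Suppose $H$, $K^-$, and $K^+$ share a maximal torus $S$. Then they are the isotropy groups of a cohomogeneity-one action of a compact Lie group if and only if the Weyl groups $N_{K^\pm}(S)/Z_{K^\pm}(S)$ generate a finite subgroup of $\operatorname{Aut}S$.
\end{corollary}

\begin{proof}
For each of the three groups, restriction identifies invariant inner products on its Lie algebra with Weyl-invariant inner products on the Lie algebra of $S$. A group of automorphisms of $S$ preserves an inner product exactly when it is finite. Now apply Theorem~\ref{thm:cyl}.
\end{proof}

\subsection{The case of odd-dimensional spheres}

When the ranks differ there are obstructions of another kind.

\begin{example}
Let $H=\Sp(1)\times\Sp(1)$ and $K^\pm=\Sp(2)\times\Sp(1)$, with the embeddings
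\[
\iota^+(s,r)=(\operatorname{diag}(s,r),\,r),\qquad
\iota^-(s,r)=(\operatorname{diag}(r,s),\,s).
\]
Each image is the stabilizer of a unit vector for the usual action on $\mathbb H^2$, so $K^\pm/H=S^7$. The two local models glue to a smooth orbispace over an interval.

An invariant inner product on $\fk^\pm$ has coefficients $a_\pm,b_\pm>0$ on the two factors. The restrictions to $\fh$ have coefficients $(a_+,\,a_++b_+)$ and $(a_-+b_-,\,a_-)$. Equality would force $b_++b_-=0$. Hence no compact group has a cohomogeneity-one action with these isotropy data.

Both maps $H^*(BK^\pm;\Q)\to H^*(BH;\Q)$ are surjective, and the cohomology of \eqref{eq:cyl} has the form
\[
H^*(BH;\Q)[e_-,e_+]/(e_-e_+)
\]
found in \cite[Thm.~1.1(b)]{CGHM} for actual actions. This ring is finitely generated and Cohen--Macaulay, and it surjects onto the cohomology of each isotropy group. These familiar properties of equivariant cohomology therefore do not detect the ambient group, while positivity in degree four does.
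\end{example}

\end{document}
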